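\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\cO{\mathcal{O}}
\def\I{\mathcal{I}}
\def\J{\mathcal{J}}
\def\K{\mathcal{K}}
\def\M{\mathcal{M}}
\def\Y{\mathcal{Y}}
\def\Z{\mathcal{Z}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\Q{\mathcal{Q}}
\def\bC{\mathbb{C}}
\def\bP{\mathbb{P}}
\def\bQ{\mathbb{Q}}
\def\bZ{\mathbb{Z}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fn{\mathfrak{n}}
\def\wt{\widetilde}
\def\lra{\longrightarrow}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\cliff}{Cliff}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\begin{document}

\title{On the syzygies of hyperplane sections}
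\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Koszul complex of a graded ring, regarded as a differential graded algebra up to quasi-isomorphism, is unchanged by taking cones and hyperplane sections. We prove the converse. Let $X$ be a smooth projective variety of dimension at least two, or a non-hyperelliptic curve, in a sufficiently positive embedding. Then every standard graded ring with the same Koszul complex as $X$ is a cone over a linear section of $X$. In particular the syzygies of $X$ determine $X$. The same holds for every K3 surface of Picard number one and genus $g\geq 18$ in its primitive embedding, so a canonical curve is a hyperplane section of such a surface exactly when it has the same syzygies. The proof rests on an analogue, for all the higher cotangent modules of the cone over $X$, of the vanishing conjectured by Wahl and proved by Arbarello, Bruno and Sernesi for canonical curves.
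\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a standard graded $\bC$-algebra, for instance the homogeneous coordinate ring of a projective variety, and set $V=R_1$. The syzygies of $R$ are the homology of the Koszul complex
\[
\K(R)=\textstyle\bigwedge V\otimes R .
\]
Here $\bigwedge^pV\otimes R_q$ has homological degree $p$ and weight $p+q$. A basic principle of the theory \cite{Gre84} is that syzygies do not change under hyperplane sections: if $t\in V$ is a non-zero-divisor, then $\K(R)\to \K(R/tR)$ is a quasi-isomorphism. It is this principle that allowed Voisin \cite{Voi02,Voi05} to compute the Betti numbers of a general canonical curve on a K3 surface.

More than Betti numbers is preserved. The complex $\K(R)$ is a commutative differential graded algebra, and the map above respects products. We call \emph{syzygy algebra} of $R$ the class of $\K(R)$ modulo chains of quasi-isomorphisms of commutative differential graded algebras preserving both gradings. The syzygy algebra of an embedded variety is that of its homogeneous coordinate ring. This is a finite amount of data: the finite dimensional space of syzygies, with its product and its higher (Massey) products. It does not include the space $V$, and a variety shares it with its cones, its linear sections and its Artinian reductions. We ask whether anything else can share it.

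The question is most natural for K3 surfaces. Wahl \cite{Wah87} found that the Gaussian map
\[
\nu:\textstyle\bigwedge^2H^0(C,K_C)\lra H^0(C,3K_C)
\]
of a curve on a K3 surface is never surjective (see also \cite{BeM87}). Arbarello, Bruno and Sernesi \cite{ABS17} proved that, among Brill--Noether--Petri curves of genus at least $12$, this property characterizes the hyperplane sections of K3 surfaces and of their limits. Their criterion is infinitesimal and looks at one curve at a time. We show that the syzygy algebra is a complete invariant of the whole linear system.

\begin{thm}\label{T:K3}
Let $S\subset\bP^g$ be a K3 surface of genus $g\ge 18$ with $\Pic(S)=\bZ\cdot\cO_S(1)$. A smooth canonical curve is a hyperplane section of $S$ if and only if it has the same syzygy algebra as $S$. A smooth non-degenerate surface with this syzygy algebra is projectively equivalent to $S$.
\end{thm}

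The phenomenon is not confined to K3 surfaces. Write $R(X,L)=\bigoplus_{q\ge0}H^0(X,L^q)$. The main result of the paper is the following.

\begin{thm}\label{T:main}
Let $X$ be a smooth connected projective variety of dimension $n$, let $L$ be a line bundle on $X$, and set $R=R(X,L)$. Assume one of the following:
\begin{itemize}
\item[(A)] $n\ge2$ and $L=K_X+dA+P$, with $A$ very ample, $P$ nef and $d\ge 3n+2$;
\item[(B)] $X$ is a K3 surface with $\Pic(X)=\bZ L$ and $L^2=2g-2$, $g\ge18$;
\item[(C)] $X$ is a non-hyperelliptic curve of genus at least $3$ and $\deg L\gg0$.
\end{itemize}
Then a standard graded algebra $R'$ has the same syzygy algebra as $R$ if and only if
\[
R'\cong \big(R/(t_1,\dots,t_c)\big)[z_1,\dots,z_e]
\]
for a regular sequence of linear forms $t_1,\dots,t_c$ and variables $z_1,\dots,z_e$, with $c,e\geq0$. In particular, a smooth non-degenerate variety of dimension at least $n$ with the syzygy algebra of $X$ is projectively equivalent to $X$.
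\end{thm}

Nothing is assumed about $R'$. Some hypothesis on $(X,L)$ is needed: a rational normal curve is a section of many scrolls, and the general K3 surfaces of genus $8$, being sections of one Grassmannian, all have the same syzygy algebra.

The reconstruction theorems known to us start from a common linear section and use the deformation theory of its cone. Ciliberto, Dedieu and Sernesi \cite{CDS20} build a universal extension from a canonical curve. R\'ios Ortiz \cite{Rio26} recovers a general canonical curve of genus at least $12$ from a general hyperplane section. In Theorem \ref{T:main} no common section is given, and its existence is part of the conclusion. Closest in spirit is a theorem of toric topology: a flag triangulation of the $2$-sphere without induced $4$-cycles is determined by the Tor algebra of its Stanley--Reisner ring \cite{FMW15}.

Our starting point is the vanishing theorem at the centre of \cite{ABS17}. Let $T^j(R)$ denote the cotangent cohomology modules of $R$. For a canonical curve $C$, Wahl \cite{Wah97} identified $T^2(R)_k$ with the dual of $H^1(\I_C^2(1-k))$. He conjectured that it vanishes for $k\le-2$ when $\cliff(C)\ge3$, and showed that $C$ is then extendable as soon as $\nu$ is not surjective; for a recent proof of this implication see \cite{ABL26}. The conjecture is proved in \cite{ABS17} for $g\ge11$. The modules $T^1$ and $T^2$ control the extensions of a given ring. To control a syzygy algebra we need all the $T^j$.

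\begin{thm}\label{T:van}
In the situation of Theorem \ref{T:main},
\[
T^j(R)_k=0\qquad\text{for all } j\ge1 \text{ and all } k\le -j .
\]
\end{thm}

The point is that the positivity required of $L$ does not grow with $j$. Combining our results with \cite{ABS17}, we find that the Wahl map measures the failure of the Torelli theorem for the syzygies of a canonical curve.

\begin{cor}\label{C:moduli}
Let $g\ge18$. There is a Zariski open subset $\mathcal U\subset M_g$, containing the smooth hyperplane sections of all the surfaces in Theorem \ref{T:K3}, such that the following holds for $C\in\mathcal U$. If $\nu$ is surjective, no other smooth canonical curve has the syzygy algebra of $C$. If it is not, then $C$ is a hyperplane section of a unique surface $\overline S\subset\bP^g$ which is not a cone, and the smooth canonical curves with the syzygy algebra of $C$ are the smooth hyperplane sections of $\overline S$.
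\end{cor}

Two things are left open. We do not prove that $\mathcal U$ contains every curve of Clifford index at least $3$, nor that the higher products can be dropped from the syzygy algebra.

The paper has two parts, which we now outline.

\medskip
\centerline{Part 1}
\medskip

The ring $R$ is Koszul. Its Koszul dual is a graded Lie algebra $\fg=\fg_1\oplus\fg_2\oplus\cdots$ with $\fg_1=V^\vee$, and the cone over $X$ is the set of $x\in\fg_1$ with $[x,x]=0$. Theorem \ref{T:van} essentially says that $\fg$ has no centre and no outer derivations of positive degree. As $x$ varies, its centralizers in $\fg_j$ form a vector bundle $\Z_j$ on $X$. For example $\Z_2=N_X(-2)$. Central elements are sections of $\Z_j$, and outer derivations give classes in $H^1(X,\Z_j)$. Movshev and Schwarz \cite{MS12} compute Lie algebra cohomology by a localization of this kind on the variety of pure spinors.

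The ranks of the $\Z_j$ grow exponentially, and we need a description of them that is uniform in $j$. We obtain it from sections of $L\boxtimes\cdots\boxtimes L$ on $X^{m+1}$ that vanish on the \emph{cycle} of diagonals
\[
x_0=x_1,\quad x_1=x_2,\quad\dots,\quad x_m=x_0 .
\]
An open chain of diagonals governs the Koszul property \cite{IM94,Bez95}, and a doubled diagonal governs Gaussian maps \cite{BEL91}. However long the cycle is, each factor of $X^{m+1}$ is involved in only two of its diagonals. A fixed amount of positivity is therefore enough to apply the Kawamata--Viehweg theorem.

\medskip
\centerline{Part 2}
\medskip

The syzygy algebra determines the ideal $\fn=\fg_2\oplus\fg_3\oplus\cdots$, by \cite{Avr98}; see also \cite{GKR07}. What has been lost is $\fg_1$, that is, the ambient projective space. It acts on $\fn$ by derivations of degree one, as the supersymmetries act on the Yang--Mills algebra in \cite{MS12}. We show that $\fn$ has no other derivations of degree one, so that
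\[
X=\big\{[D]\ :\ D\in\Der_1(\fn),\ D\neq0,\ D^2=0\big\}.
\]
Indeed, an extra derivation could be bracketed with elements of $\fg_1$ until it normalizes $\fg$. It would then be an outer derivation of $\fg$, possibly of large degree. This is why Part 1 must treat all degrees. Finally, the degree one part of the Lie algebra of $R'$ also acts on $\fn$, hence maps to $\fg_1$, and this linear map presents $R'$ as a cone over a section of $R$.

\part{}

\section{The Lie algebra of a graded ring}\label{S:lie}

We work over $\bC$. A graded Lie algebra $\fh=\bigoplus_{j\ge1}\fh_j$ has finite dimensional components, and its brackets and derivations obey the Koszul sign rule. We write $\Der_j(\fh)$ for its derivations of degree $j$. Its Chevalley--Eilenberg algebra $C(\fh)$ is the free graded-commutative algebra on the spaces $\fh_j^\vee$, placed in homological degree $j-1$ and weight $j$, with the quadratic differential dual to the bracket.

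We recall some standard facts from \cite[\S\S7.2, 10.2]{Avr98}, \cite[\S3]{GKR07} and \cite{PP05}. A standard graded algebra $R$ has a minimal model $M\to R$. This is a quasi-isomorphism from a free graded-commutative algebra with decomposable differential, whose generators of homological degree zero are $V=R_1$. Let $\fg_j$ be the dual of the space of generators of homological degree $j-1$. The quadratic part of the differential makes $\fg=\bigoplus\fg_j$ a graded Lie algebra, the homotopy Lie algebra of $R$. We set
\[
\fn=\textstyle\bigoplus_{j\ge2}\fg_j .
\]

The ring $R$ is Koszul if and only if each $\fg_j^\vee$ is of pure weight $j$. In this case $M=C(\fg)$ for reasons of weight, so that
\begin{equation}\label{E:quadrics}
R=\Sym V/(\fg_2^\vee),
\end{equation}
where $\fg_2^\vee\subset\Sym^2V$ is dual to the bracket. Moreover $\fg$ is generated by $\fg_1=V^\vee$, and its enveloping algebra $U$ is the quadratic dual of $R$. Explicitly, set $W_0=\bC$, $W_1=V$, $W_2=\ker(V\otimes V\to R_2)$ and
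\[
W_m=\bigcap_{i=0}^{m-2}V^{\otimes i}\otimes W_2\otimes V^{\otimes (m-2-i)}\subset V^{\otimes m}.
\]
Then $U_m=W_m^\vee$, as a quotient of $(V^\vee)^{\otimes m}$.

\begin{lemma}\label{L:invariance}
Let $R$ be Koszul.
\begin{itemize}
\item[(i)] If $R'$ has the same syzygy algebra as $R$, then $R'$ is Koszul and $\fn'\cong\fn$.
\item[(ii)] The Lie algebra $\fn$ is generated in degrees at most $\dim V+1$.
\item[(iii)] If $t\in V$ is a non-zero-divisor, the Lie algebra of $R/tR$ is $t^\perp\oplus\fn\subset\fg$.
\end{itemize}
\end{lemma}

\begin{proof}
For any $R$ we have quasi-isomorphisms $\K(R)\leftarrow\bigwedge V\otimes M\to M/(V)$. Thus $M/(V)$ is a minimal model of $\K(R)$. In characteristic zero a minimal model depends, up to isomorphism, only on the quasi-isomorphism class. Hence so does $\fn$, together with its weights. This gives (i).

If $R$ is Koszul then $M/(V)=C(\fn)$. So the dual of $\fn/[\fn,\fn]$ in degree $j$ is the homology of $\K(R)$ in homological degree $j-1$ and weight $j$. This gives (ii). For (iii), note that $M/tM$ is a minimal model of $R/tR$.
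\end{proof}

\section{A digression on cycles of diagonals}\label{S:cycles}

Let $X$ be a smooth connected projective variety of dimension $n\geq1$, with canonical bundle $\omega$ and cotangent bundle $\Omega$. A sheaf is \emph{acyclic} if it has no cohomology in positive degree. For a partition $\mu$ we denote by $|\mu|$ its size, by $h(\mu)$ its number of parts, and by $S_\mu$ the Schur functor. If $B$ is a divisor on $X$, then $B_i$ is its pull-back to a power of $X$ from the $i$-th factor. Let $E$ be the exceptional divisor of the blow-up of $X\times X$ along the diagonal $\Delta$.

\begin{defin}\label{D:adm}
A line bundle $L$ on $X$ is \emph{admissible} if:
\begin{itemize}
\item[(a)] there is an ample $\bQ$-divisor $B$ such that $B_1+B_2-E$ is nef, while $L-2nB$ and $L-K_X-2nB$ are ample;
\item[(b)] $\omega\otimes L^a\otimes S_\mu\Omega$ is acyclic whenever $1\le|\mu|\le n$ and $a>h(\mu)$;
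\item[(c)] $\omega\otimes L\otimes\Omega$ is acyclic.
\end{itemize}
\end{defin}

Until the end of Section \ref{S:centralizers} we fix an admissible $L$ and set $R=R(X,L)$. Let $N$ denote any one of the line bundles $L^a$ and $\omega\otimes L^a$, with $a\ge1$. By (a), $N-K_X-2nB$ is ample. We number the factors of $X^{m+1}$ from $0$ to $m$. A pair $e=\{i,k\}$ defines a diagonal $\{x_i=x_k\}$, whose ideal we call $\I_e$. For multiplier ideals we refer to \cite[Chapter 9]{Laz04}.

\begin{lemma}\label{L:nadel}
Let $c_e\ge0$ be integers such that $w_i:=\sum_{e\ni i}c_e\le 2n$ for every $i$. Then
\[
(N\boxtimes L^{\boxtimes m})\otimes\J\Big(\prod_e\I_e^{c_e}\Big)
\]
is acyclic on $X^{m+1}$.
\end{lemma}

\begin{proof}
Let $f:Y\to X^{m+1}$ be a common log resolution of the $\I_e$, with $\I_e\cdot\cO_Y=\cO_Y(-F_e)$. For $e=\{i,k\}$ the divisor $D_e=f^*(B_i+B_k)-F_e$ is a pull-back of $B_1+B_2-E$, hence nef. Therefore
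\begin{multline*}
f^*\big(N\boxtimes L^{\boxtimes m}-K_{X^{m+1}}\big)-\sum_e c_eF_e\\
=\sum_e c_eD_e+f^*\Big((N-K_X-w_0B)_0+\sum_{i\ge1}(L-K_X-w_iB)_i\Big)
\end{multline*}
is nef and big. By the Kawamata--Viehweg theorem, its sum with $K_Y$ has no higher cohomology and no higher direct images. The direct image of this sum is the sheaf in the statement.
\end{proof}

Recall that $\J(\I^{n+c-1})=\I^c$ for the ideal of a smooth subvariety of codimension $n$. Recall also that the multiplier ideal of a product of ideals in disjoint sets of coordinates is the product of their multiplier ideals. The argument for (ii) below is the one of \cite{IM94,Bez95}.

\begin{lemma}\label{L:chain}
{\rm(i)} The sheaf $(N\boxtimes L)\otimes\I_\Delta^c$ is acyclic for $1\le c\le n+1$.

{\rm(ii)} The ring $R$ is standard graded and Koszul. In particular $L$ is very ample.

\noindent Both statements use only condition {\rm(a)}.
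\end{lemma}

\begin{proof}
For (i), apply Lemma \ref{L:nadel} to one pair, with exponent $n+c-1\le 2n$.

For (ii), let $\I_i$ be the ideal of $\Delta_i=\{x_i=x_{i+1}\}$, for $0\le i<m$. Locally these ideals are generated by disjoint sets of coordinates. So $\J(\prod\I_i^n)=\prod\I_i=\bigcap\I_i$, and there is an exact sequence
\[
0\lra\I_0\I_1\cdots\I_{m-1}\lra\I_1\cdots\I_{m-1}\lra(\I_1\cdots\I_{m-1})\cdot\cO_{\Delta_0}\lra0 .
\]
Twist it by $L^q\boxtimes L^{\boxtimes m}$, with $q\ge1$. The first term is acyclic by Lemma \ref{L:nadel}. Taking sections, we see that $R_q\otimes W_m$ maps onto the kernel of $R_{q+1}\otimes W_{m-1}\to R_{q+2}\otimes W_{m-2}$, where $W_{-1}=0$. For $q=0$ this holds by the definition of $W_m$. Hence $R\otimes W_\bullet$ is a linear free resolution of $\bC$.
\end{proof}

We now close the chain. Set $\Delta_m=\{x_m=x_0\}$, with ideal $\I_m$, and
\[
\I_{\rm cyc}=\I_0\cap\I_1\cap\dots\cap\I_m\subset\cO_{X^{m+1}} .
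\]

\begin{prop}\label{P:cycle}
The sheaf $\big((\omega\otimes L^a)\boxtimes L^{\boxtimes m}\big)\otimes\I_{\rm cyc}$ is acyclic for all $m\ge1$ and $a\ge1$.
\end{prop}

\begin{proof}
For $m=1$ this is Lemma \ref{L:chain}(i). Let $m\ge2$ and let $\delta\cong X$ be the small diagonal, which has codimension $nm$.

\medskip
\emph{Claim:} $\J:=\J(\I_0^n\cdots\I_m^n)=\I_{\rm cyc}\cap\I_\delta^{\,n+1}$.
\medskip

Let $\beta$ be the blow-up of $\delta$, with exceptional divisor $F$, and let $\I_i'$ be the ideal of the strict transform of $\Delta_i$. The ideal $\I_i$ pulls back to $\I_i'(-F)$. We check that $\cO(-F)$ and the $\I'_i$ are locally generated by disjoint sets of coordinates. Away from $F$ this is clear, because the $\Delta_i$ through a point outside $\delta$ do not make up the whole cycle.

Near a point of $\delta$ take analytic coordinates on $X$, and set $u_i=x_{i+1}-x_i\in\bC^n$, with indices modulo $m+1$. Then $\Delta_i=\{u_i=0\}$, and the only relation is $\sum u_i=0$. At a point $[u_0:\dots:u_m]$ of $F$ at least two of the $u_i$ are non-zero. Eliminate one of them, and take a non-zero coordinate $\ell$ of another as an equation of $F$. Then $\ell$ and the entries of the $u_i/\ell$, for the indices $i$ such that $u_i$ vanishes at the point, are part of a system of coordinates.

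The birational transformation rule now gives
\[
\J=\beta_*\Big(\cO\big((nm-1)F-n(m+1)F\big)\cdot\prod_i\I'_i\Big)
=\beta_*\Big(\cO\big(-(n+1)F\big)\cap\bigcap_i\I'_i\Big),
\]
which proves the Claim.

\medskip
By Lemma \ref{L:nadel} the Proposition holds with $\J$ in place of $\I_{\rm cyc}$. The quotient $\I_{\rm cyc}/\J$ has a filtration with graded pieces
\[
(\I_{\rm cyc}\cap\I_\delta^c)/(\I_{\rm cyc}\cap\I_\delta^{c+1})\subset\Sym^c(\Omega\otimes\bC^m),\qquad 1\le c\le n .
\]
In the coordinates $u_i$ the ideal $\I_{\rm cyc}$ is homogeneous and $GL_n$-invariant. So each piece is the bundle associated with a subrepresentation of $\Sym^c(\bC^n\otimes\bC^m)$. By Cauchy's formula it is a direct sum of bundles $S_\mu\Omega$ with $|\mu|=c$ and $h(\mu)\le m$. Our line bundle restricts to $\omega\otimes L^{a+m}$ on $\delta$. The twisted pieces are therefore acyclic by (b).
\end{proof}

\section{The Hochschild complex along $X$}\label{S:hochschild}

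Evaluating the first or the last factor of $W_m\subset V^{\otimes m}$ at a point of $X$ gives maps
\[
\lambda,\rho:W_m\otimes\cO_X\lra W_{m-1}\otimes L ,
\]
with $\lambda^2=\rho^2=0$ and $\lambda\rho=\rho\lambda$. Set $b=\lambda+(-1)^m\rho$, and define subsheaves of $W_m\otimes\cO_X$ by
\[
\M_m=\ker\lambda\cap\ker\rho,\qquad \Y_m=\ker b .
\]
Since $R$ is Koszul, the same formula $\lambda+(-1)^m\rho$ makes $R\otimes W_\bullet\otimes R$ a free resolution of $R$ over $R\otimes R$ \cite{Pri70}. Here $\lambda$ and $\rho$ multiply the first and the last factor into the adjacent copy of $R$.

\begin{lemma}\label{L:Y}
For $m\ge2$ there is an exact sequence
\[
0\lra\M_m\lra\Y_m\overset{\lambda}{\lra}\M_{m-1}\otimes L\lra0 .
\]
\end{lemma}

\begin{proof}
On $\Y_m$ we have $\lambda=\pm\rho$. Hence $\lambda$ maps $\Y_m$ to $\M_{m-1}\otimes L$, with kernel $\M_m$. Only surjectivity needs proof.

Let $\Gamma$ be the ring of an affine open set on which $L$ is trivial. A trivialization gives a homomorphism $\xi:R\to\Gamma$ such that $\xi(V)$ generates the unit ideal. The complex $(W_\bullet\otimes\Gamma,\lambda)$ computes $\Tor^R(\Gamma,\bC)$, which is killed by $\xi(V)$. So this complex is exact.

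Let $s$ be a variable, and define $\xi_s:R\to\Gamma[s]$ by $\xi_s(r)=(1+s)^{\deg r}\xi(r)$. Regard $\Gamma[s]$ as an algebra over $R\otimes R$ through $(\xi_s,\xi)$. The complex
\[
\big(W_\bullet\otimes\Gamma[s],\ b+s\lambda\big)
\]
computes $\Tor^{R\otimes R}(R,\Gamma[s])$. This module is killed by the elements $\xi_s(v)-\xi(v)=s\,\xi(v)$, for $v\in V$, and hence by $s$.

A section $z$ of $\M_{m-1}$ is a cycle of this complex. Therefore $sz=(b+s\lambda)y$ for some $y=y_0+y_1s+\dots+y_ks^k$. Take $k$ minimal. If $k\ge1$, the coefficient of $s^{k+1}$ gives $\lambda y_k=0$, so $y_k=\lambda w$ for some $w$. But then $y-s^{k-1}(b+s\lambda)w$ is a solution of lower degree. Hence $k=0$, which means that $by_0=0$ and $\lambda y_0=z$.
\end{proof}

\begin{cor}\label{C:Y}
Let $a\ge1$, and let $\mathcal P$ be the kernel of the map from $V\otimes\cO_X$ to the bundle $P^1(L)$ of first order jets. The following sheaves are acyclic:
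\[
\omega\otimes L^a\otimes\mathcal P,\qquad \omega\otimes L^a\otimes\M_m\quad(m\ge1),\qquad \omega\otimes L^a\otimes\Y_m\quad(m\ge2).
\]
\end{cor}

\begin{proof}
Let $\pi:X^{m+1}\to X$ be the projection to the factor $0$, and set $\F=(\cO_X\boxtimes L^{\boxtimes m})\otimes\I_{\rm cyc}$. Inside $V^{\otimes m}\otimes\cO_X$, vanishing on $\Delta_1,\dots,\Delta_{m-1}$ defines $W_m\otimes\cO_X$. Vanishing on $\Delta_0$ and on $\Delta_m$ defines the kernels of $\lambda$ and $\rho$. So $\pi_*\F=\M_m$.

Proposition \ref{P:cycle} for $a\gg0$ shows that $R^i\pi_*\F=0$ for $i>0$. The same Proposition and the Leray spectral sequence then give the assertion about $\M_m$ for all $a\ge1$. The assertion about $\mathcal P=\pi_*((\cO_X\boxtimes L)\otimes\I_\Delta^2)$ follows in the same way from Lemma \ref{L:chain}(i). The one about $\Y_m$ follows from Lemma \ref{L:Y}.
\end{proof}

\section{The centralizer bundles}\label{S:centralizers}

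Let $\fg$ be the Lie algebra of $R$. By \eqref{E:quadrics} the affine cone over $X$ is
\[
\widehat X=\{x\in\fg_1:[x,x]=0\}.
\]
The operators $\ad x$, for $x\in\widehat X$, have square zero and depend linearly on $x$. They define maps $\fg_j\otimes\cO_X\to\fg_{j+1}\otimes L$. We call $\Z_j$ the kernel.

\begin{lemma}\label{L:Z}
The sheaves $\Z_j$ are subbundles, and for $j\ge1$ there are exact sequences
\begin{equation}\label{E:Z}
0\lra\Z_j\lra\fg_j\otimes\cO_X\lra\Z_{j+1}\otimes L\lra0 .
\end{equation}
Set $\Q_j=\Z_{j+1}\otimes L$. Then $\Z_1=P^1(L)^\vee$ and $\Q_1^\vee=\mathcal P$. For $j\ge2$ the inclusion $\Q_j^\vee\subset\fg_j^\vee\otimes\cO_X$ is a direct summand of the inclusion $\Y_j\subset W_j\otimes\cO_X$.
\end{lemma}

\begin{proof}
Fix $x\in\widehat X\setminus\{0\}$. On $U_{m-1}$ we have $(\ad x)u=xu+(-1)^mux$, so $\ad x$ is the transpose of the fibre of $b$ at $x$. Thus the complex $(U,\ad x)$ is dual to a complex computing $\Tor^{R\otimes R}(R,\bC_{(x,x)})$. The cone is smooth of dimension $n+1$ at $x$. So the cohomology of $(U,\ad x)$ has dimension $\binom{n+1}{m}$ in degree $m$.

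By the Poincar\'e--Birkhoff--Witt theorem, $U$ is isomorphic as a $\fg$-module to the graded-symmetric algebra of $\fg$. Hence $H(U,\ad x)$ is the graded-symmetric algebra of $H(\fg,\ad x)$. In degree one the latter is the tangent space $T_x\widehat X$. The exterior algebra of this space already accounts for all of $H(U,\ad x)$. So $(\fg,\ad x)$ is exact in degrees at least two, and all its differentials have rank independent of $x$. This proves \eqref{E:Z} and the description of $\Z_1$ and $\Q_1$.

For $j\ge2$, exactness shows that $\Q_j$ is the cokernel of $\fg_{j-1}\otimes L^{-1}\to\fg_j\otimes\cO_X$. So $\Q_j^\vee$ is the kernel of the transposed map. Since $\fg$ is a direct summand of the $\fg$-module $U$, this map is a direct summand of $b$.
\end{proof}

\begin{prop}\label{P:Z}
We have $H^i(X,\Z_j)=0$ for all $j\ge1$ and all $i<n$.
\end{prop}

\begin{proof}
By Serre duality it suffices to show that $\omega\otimes\Z_j^\vee$ is acyclic. For $j=1$ this bundle is an extension of $\omega\otimes L$ by $\omega\otimes L\otimes\Omega$, and we apply Kodaira vanishing and (c). For $j\ge2$ it equals $\omega\otimes L\otimes\Q_{j-1}^\vee$, and we apply Lemma \ref{L:Z} and Corollary \ref{C:Y}.
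\end{proof}

For $n\ge2$ it follows from \eqref{E:Z} that $\fg_j\to H^0(X,\Q_j)$ is surjective. For curves a further argument is required.

\begin{prop}\label{P:curves}
Let $X$ be a non-hyperelliptic curve of genus at least $3$. If $\deg L\gg0$, then $\fg_j\to H^0(X,\Q_j)$ is surjective for all $j\ge1$.
\end{prop}

\begin{proof}
On a curve every line bundle of large degree is admissible. By duality we must show that $H^1(\omega\otimes\Q_j^\vee)\to\fg_j^\vee\otimes H^1(\omega)$ is injective. Consider the line bundles
\[
\G=L^{\boxtimes j}(-\Delta_1-\dots-\Delta_{j-1})\ \text{ on } X^j,\qquad
\F=(\cO_X\boxtimes\G)(-\Delta_0-\Delta_j)\ \text{ on } X\times X^j .
\]
We have $H^0(\G)=W_j$. The sheaf $\pi_*\F$ is $\Q_1^\vee$ if $j=1$, and $\M_j$ if $j\ge2$. In the second case $H^1(\omega\otimes\M_j)\to H^1(\omega\otimes\Y_j)$ is surjective, by Lemma \ref{L:Y} and Corollary \ref{C:Y}. By Lemma \ref{L:Z} it is therefore enough, in both cases, to prove that $H^1(\omega\otimes\pi_*\F)\to W_j\otimes H^1(\omega)$ is injective. By the Leray spectral sequence of $\pi$, this follows from the injectivity of
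\begin{equation}\label{E:curves}
H^1(X^{j+1},\pi^*\omega\otimes\F)\lra H^1(X^{j+1},\omega\boxtimes\G).
\end{equation}

Now use the other projection $q:X^{j+1}\to X^j$. As $X$ is not hyperelliptic, $H^1(\omega(-x-y))\to H^1(\omega)$ is an isomorphism for all $x,y\in X$. Hence the inclusion $\pi^*\omega\otimes\F\subset\omega\boxtimes\G$ induces an isomorphism on $R^1q_*$. The spaces $H^0(\omega(-x-y))$ form a vector bundle $\mathcal E$ on $X\times X$. Let $\mathcal E'$ be its pull-back to $X^j$ by $(x_1,x_j)$. Then $q_*(\pi^*\omega\otimes\F)=\G\otimes\mathcal E'$, and the kernel of \eqref{E:curves} lies in $H^1(X^j,\G\otimes\mathcal E')$.

Fix a very ample divisor $B$ such that $\mathcal E(B_1+B_2)$ is Nakano positive, and assume $\deg L>\deg(K_X+2B)$. This condition does not involve $j$. The bundle $\G\otimes\mathcal E'(-K_{X^j})$ is the tensor product of the Nakano semipositive bundle $\mathcal E'(B_1+B_j)$ with the line bundle
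\[
\sum_{i=1}^{j-1}(B_i+B_{i+1}-\Delta_i)+\sum_{i=1}^j(L-K_X-2B)_i ,
\]
which is ample. Nakano's vanishing theorem gives $H^1(X^j,\G\otimes\mathcal E')=0$.
\end{proof}

\section{Proof of Theorem \ref{T:van}}\label{S:proofvan}

\begin{lemma}\label{L:adm}
In the cases {\rm(A)} and {\rm(B)} of Theorem \ref{T:main}, $L$ is admissible.
\end{lemma}

\begin{proof}
(A) Take $B=A$. The sheaf $(A\boxtimes A)\otimes\I_\Delta$ is globally generated, and $K_X+(n+1)A$ is nef. Since $d\ge3n+2$, condition (a) follows.

For the other two conditions we use Demailly's theorem (\cite{Dem88}, \cite[\S7.3]{Laz04}): if $\mathcal E$ is a globally generated vector bundle and $H$ is an ample line bundle, then $\omega\otimes S_\mu\mathcal E\otimes(\det\mathcal E)^{h(\mu)}\otimes H$ is acyclic. Take $\mathcal E=\Omega(2A)$, whose determinant is $K_X+2nA$, and write $h=h(\mu)$. Then $\omega\otimes L^a\otimes S_\mu\Omega$ has the form above, with
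\[
H=h\,(L-K_X-2nA)+(a-h-1)L+(L-2|\mu|A).
\]
This is ample if $a>h$ and $|\mu|\le n$, which gives (b). For $a=1$ and $\mu=(1)$ it equals $(d-2n-2)A+P$, which gives (c).

(B) Put $k=g-1\ge17$. By \cite[Proposition 13.1, Lemma 13.3]{BaM14}, the nef cone of the Hilbert square $X^{[2]}$ is spanned by $L$ and $L-\theta\epsilon$. Here $2\epsilon$ is the divisor of non-reduced subschemes, and:
\begin{itemize}
\item $\theta=2ky/x$, if $x^2-4ky^2=5$ has a minimal positive solution $(x,y)$;
\item otherwise $\theta=\sqrt k$, if $k$ is a square;
\item otherwise $\theta=ky/x$, for the minimal positive solution of $x^2-ky^2=1$.
\end{itemize}
In the first case $\theta^2=k-5k/x^2>k-5/4$, and $k\ne17$ because $5$ is not a square modulo $17$. In the third case $\theta^2=k-k/x^2>k-1$. So $\theta>4$ in every case. The class $L-\theta\epsilon$ pulls back to $L_1+L_2-\theta E$ on the blow-up of $X\times X$. Thus $B=L/\theta$ satisfies (a).

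Let $a\ge2$. By Lemma \ref{L:chain}(i), the sheaves $(L^{a-1}\boxtimes L)\otimes\I_\Delta^c$ are acyclic for $c=1,2,3$. Hence so are their successive quotients $L^a\otimes\Omega$ and $L^a\otimes\Sym^2\Omega$. Since $\bigwedge^2\Omega$ is trivial, (b) follows. Condition (c) is a case of Totaro's theorem \cite{Tot20} that Bott vanishing holds on a K3 surface of Picard number one and degree at least $24$.
\end{proof}

By Propositions \ref{P:Z} and \ref{P:curves}, in all three cases of Theorem \ref{T:main} we now have
\begin{equation}\label{E:key}
H^0(X,\Z_j)=0\quad\text{and}\quad \fg_j\to H^0(X,\Z_{j+1}\otimes L)\ \text{ is surjective},\qquad j\ge1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:van}]
Since $C(\fg)$ is a free model of $R$, cotangent cohomology is computed by the derivations from $C(\fg)$ to $R$. Thus $T^j(R)$ is the middle cohomology of
\[
R\otimes\fg_j\lra R\otimes\fg_{j+1}\lra R\otimes\fg_{j+2}.
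\]
The maps are the bracket with the tautological element of $V\otimes\fg_1$, and $R_q\otimes\fg_{j+1}$ has degree $q-j-1$. So $T^j(R)_k=0$ for $k<-j-1$, while
\[
T^j(R)_{-j-1}=H^0(\Z_{j+1}),\qquad T^j(R)_{-j}=\operatorname{Coker}\big(\fg_j\to H^0(\Z_{j+1}\otimes L)\big).
\]
Both vanish by \eqref{E:key}.
\end{proof}

Part 2 uses the result in the following form.

\begin{cor}\label{C:inner}
In the situation of Theorem \ref{T:main}, the centre of $\fg$ is zero and every derivation of $\fg$ of positive degree is inner.
\end{cor}

\begin{proof}
A central element of degree $j$ is a section of $\Z_j$, hence zero. Let $D\in\Der_j(\fg)$, with $j\ge1$. Applying $D$ to $[x,x]=0$ gives $[x,Dx]=0$ for $x\in\widehat X$. So $x\mapsto Dx$ is a section of $\Z_{j+1}\otimes L$. By \eqref{E:key} there is a $y\in\fg_j$ with $Dx=[y,x]$ for all $x\in\widehat X$. These elements span $\fg_1$, which generates $\fg$. Hence $D=\ad y$.
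\end{proof}

\part{}

\section{Recovering the ambient space}\label{S:derivations}

In this section and the next, $R$ is any Koszul algebra, and $\fn\subset\fg$ are as in Section \ref{S:lie}. The action of $\fg$ on its ideal $\fn$ gives maps
\[
\alpha_j:\fg_j\lra\Der_j(\fn).
\]

\begin{prop}\label{P:der}
Suppose that the centre of $\fg$ is zero and that every derivation of $\fg$ of positive degree is inner. Then $\alpha_j$ is an isomorphism for all $j\ge1$.
\end{prop}

\begin{proof}
A graded $\fg$-module on which $\fn$ acts trivially is a module over the finite dimensional exterior algebra $\bigwedge\fg_1$. If it is non-zero, it therefore contains a non-zero homogeneous element killed by $\fg$.

The kernel of $\alpha=\bigoplus\alpha_j$ is the centralizer of $\fn$ in $\fg$, and it is such a module. An element of it killed by $\fg$ is central. Hence $\alpha$ is injective, and we regard $\fg$ as a subalgebra of $\Der_{>0}(\fn)$.

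For $D\in\Der_{>0}(\fn)$ and $y\in\fn$ we have $[D,\ad y]=\ad(Dy)$. So $\fn$ acts trivially on $\Der_{>0}(\fn)/\fg$. If this quotient were non-zero, there would be a homogeneous $D\notin\fg$ with $[D,\fg]\subset\fg$. Then $[D,-]$ would be a derivation of $\fg$ of positive degree whose restriction to $\fn$ is $D$. It is inner by hypothesis, so $D\in\fg$, a contradiction.
\end{proof}

\section{The universal extension}\label{S:universal}

We shall also apply the next theorem to hyperplane sections, for which $\alpha_1$ is not surjective. We therefore work under the weaker hypothesis
\begin{equation}\label{E:H}
\alpha_1 \text{ and }\alpha_3\text{ are injective, and }\alpha_2\text{ is bijective.}
\end{equation}

\begin{thm}\label{T:univ}
Let $R$ be a Koszul algebra satisfying \eqref{E:H}. There is a standard graded algebra $\wt R$, with $\wt R_1=\Der_1(\fn)^\vee$, having the following properties.
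\begin{itemize}
\item[(i)] A standard graded algebra has the syzygy algebra of $R$ if and only if it is isomorphic to $\big(\wt R/(t_1,\dots,t_c)\big)[z_1,\dots,z_e]$, for a regular sequence of linear forms $t_1,\dots,t_c$.
\item[(ii)] The quadrics defining $\wt R$ have no common vertex.
\item[(iii)] If $\alpha_1$ is bijective, then $\wt R=R$.
\end{itemize}
\end{thm}

\begin{proof}
The space $\Der_1(\fn)$ is finite dimensional by Lemma \ref{L:invariance}(ii). Set
\[
\wt\fg=\Der_1(\fn)\oplus\fn .
\]
For $D,D'\in\Der_1(\fn)$ and $y\in\fn$, define
\[
[D,y]=Dy,\qquad [D,D']=\alpha_2^{-1}(DD'+D'D).
\]
The natural map $\wt\fg\to\Der(\fn)$ preserves brackets. This gives the Jacobi identity whenever one of the three arguments lies in $\fn$. For three arguments of degree one, the Jacobi expression lies in the kernel of $\alpha_3$, and so vanishes. Thus $\wt\fg$ is a graded Lie algebra, and it contains $\fg$ through $\alpha_1$. Put $\wt V=\Der_1(\fn)^\vee$ and
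\[
\wt R=H_0\big(C(\wt\fg)\big)=\Sym\wt V/(\fn_2^\vee).
\]
Property (iii) is \eqref{E:quadrics}. A common vertex of the quadrics is an element $D$ commuting with $\wt\fg_1$. It then commutes with $\fg$, which is generated by $\fg_1$, so that $D=0$ as a derivation of $\fn$. This is (ii).

\medskip
\emph{Claim: $R$ is the quotient of $\wt R$ by a regular sequence of linear forms.}
\medskip

Let $t_1,\dots,t_r$ be a basis of $\fg_1^\perp\subset\wt V$, and set $C_i=C(\wt\fg)/(t_1,\dots,t_i)$. Then $C_r=C(\fg)$, whose homology is $R$, concentrated in homological degree zero. Suppose the homology of $C_i$ is concentrated in degree zero, and consider
\[
0\lra C_{i-1}\overset{t_i}{\lra}C_{i-1}\lra C_i\lra0 .
\]
Multiplication by $t_i$ is injective on $H_0(C_{i-1})$ and surjective on $H_p(C_{i-1})$ for $p>0$. It raises weights, which are bounded below, so $H_p(C_{i-1})=0$ for $p>0$. Descending induction on $i$ proves the Claim.

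\medskip
It follows that $\wt R$, and all the algebras listed in (i), have the syzygy algebra of $R$.

Conversely, let $R'$ have this syzygy algebra, and set $V'=R'_1$. By Lemma \ref{L:invariance}(i), $R'$ is Koszul and we may write its Lie algebra as $\fg'=\fg'_1\oplus\fn$. The action on $\fn$ gives a linear map
\[
\alpha':\fg'_1\lra\Der_1(\fn).
\]
For $x,y\in\fg'_1$, the element $[x,y]\in\fn_2$ acts on $\fn$ as $\alpha'(x)\alpha'(y)+\alpha'(y)\alpha'(x)$. Hence $[x,y]=[\alpha'x,\alpha'y]$ in $\wt\fg$. Dually, the transposed map $\wt V\to V'$ carries the quadrics of $\wt R$ onto those of $R'$. Let $\Lambda$ be its kernel and $e$ the dimension of its cokernel. By \eqref{E:quadrics},
\[
R'\cong\big(\wt R/(\Lambda)\big)[z_1,\dots,z_e].
\]

It remains to see that a basis of $\Lambda$ is a regular sequence. The algebras $R'$ and $\wt R$ have the same graded Betti numbers, so their Hilbert series satisfy
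\[
(1-s)^{\dim V'}H_{R'}(s)=(1-s)^{\dim\wt V}H_{\wt R}(s).
\]
Since $\dim V'=\dim\wt V-\dim\Lambda+e$, this reads
\[
H_{\wt R/(\Lambda)}(s)=(1-s)^{\dim\Lambda}H_{\wt R}(s).
\]
By Stanley's criterion \cite[Corollary 3.2]{Sta78}, this identity holds only for regular sequences.
\end{proof}

\section{The main theorems}\label{S:main}

We begin with a remark used in all three proofs. Suppose that $R$ is not a polynomial ring, and that $R'=R''[z_1,\dots,z_e]$ is as in Theorem \ref{T:univ}(i), with $e\ge1$. The ring $R''$ has the Betti numbers of $R$, so it is not regular at the origin. Hence $\Proj R'$ is a cone, singular along its vertex. In other words,
\begin{equation}\label{E:smooth}
\text{if }\Proj R'\text{ is smooth, or is not a cone, then }e=0 .
\end{equation}

\subsection{Proof of Theorem \ref{T:main}}
The ring $R$ is Koszul by Lemma \ref{L:chain}(ii), since $L$ is admissible. By Corollary \ref{C:inner} and Proposition \ref{P:der}, all the maps $\alpha_j$ are isomorphisms. So Theorem \ref{T:univ} applies, with $\wt R=R$, and gives the first assertion.

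The ring $R$ is not a polynomial ring, because $\fg$ has no centre. If $R'$ is the coordinate ring of a smooth variety $X'$ with the same syzygy algebra, then $e=0$ by \eqref{E:smooth}, and $\dim X'=n-c$. If $\dim X'\ge n$, then $c=0$ and $R'\cong R$. \qed

\subsection{Proof of Theorem \ref{T:K3}}
Let $L=\cO_S(1)$ and $R=R(S,L)$. We have $H^1(S,L^q)=0$ for all $q$, so the canonical ring of a smooth hyperplane section $\{t=0\}$ is $R/tR$. It therefore has the syzygy algebra of $S$.

Conversely, let $C$ be a smooth canonical curve with this syzygy algebra. By Theorem \ref{T:main}(B) and \eqref{E:smooth}, its coordinate ring is $R/(t_1,\dots,t_c)$. Comparing dimensions gives $c=1$, so $C$ is a hyperplane section of $S$. The statement on surfaces is part of Theorem \ref{T:main}. \qed

\subsection{Proof of Corollary \ref{C:moduli}}
The canonical ring of a curve with $\cliff(C)\ge2$ is Koszul \cite{PaP97}. Let $\mathcal U$ be the set of curves with $\cliff(C)\ge3$ whose canonical ring satisfies \eqref{E:H} and $\dim\Der_1(\fn)\le g+1$.

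\medskip
\emph{The set $\mathcal U$ contains the smooth sections of a surface $S$ as in Theorem \ref{T:K3}.} Such a curve has no linear series with negative Brill--Noether number \cite{Laz86}, so its Clifford index is at least $3$. By Lemma \ref{L:invariance}(iii), its Lie algebra is obtained from that of $S$ by replacing $\fg_1$ with a hyperplane. For $S$ all the $\alpha_j$ are isomorphisms. So \eqref{E:H} holds for the curve, and $\dim\Der_1(\fn)=g+1$.

\medskip
\emph{The set $\mathcal U$ is open.} The condition $\cliff(C)\geq3$ is open. In a family of Koszul canonical rings over a smooth base, the dimensions of the $U_j$ and of the $\fg_j$ are fixed by the Hilbert series. So the $\fg_j$ form vector bundles and the brackets are bundle maps. By Lemma \ref{L:invariance}(ii), a derivation of $\fn$ is determined by its values in degrees at most $g+1$. The injectivity of $\alpha_j$ is thus an open condition.

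For $k\ge g+1$, consider the linear maps $\fn_{\le k}\to\fn$ of degree $j$ that satisfy the Leibniz rule in degrees at most $k$. They form the kernel of a bundle map, so their dimension is upper semicontinuous. As $k$ grows these spaces decrease to $\Der_j(\fn)$. Hence $\dim\Der_j(\fn)$ is upper semicontinuous, and the remaining conditions are open.

\medskip
Now let $C\in\mathcal U$, with canonical ring $R$, and let $\wt R$ be given by Theorem \ref{T:univ}. Then $\dim\wt R_1$ is $g$ or $g+1$. We use the theorem of \cite{Wah97,ABS17}: if $g\ge11$ and $\cliff(C)\ge3$, then $\nu$ fails to be surjective exactly when $C$ is a hyperplane section of a surface $\overline S\subset\bP^g$ which is not a cone. Such a surface is projectively normal \cite{Epe83}, so its coordinate ring has the syzygy algebra of $C$. By Theorem \ref{T:univ}(i) and \eqref{E:smooth}, this ring is a quotient of $\wt R$ by linear forms. It has $g+1$ generators, so it equals $\wt R$.

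If $\dim\wt R_1=g$, no such surface exists and $\nu$ is surjective. Here $\wt R=R$, and by \eqref{E:smooth} the only smooth curve with this syzygy algebra is $C$.

If $\dim\wt R_1=g+1$, then $\overline S=\Proj\wt R$ is a surface with hyperplane section $C$. It is not a cone, by Theorem \ref{T:univ}(ii). So $\nu$ is not surjective, and $\overline S$ is the only extension of $C$ up to projective equivalence. By Theorem \ref{T:univ}(i) and \eqref{E:smooth}, the smooth canonical curves with the syzygy algebra of $C$ are the smooth hyperplane sections of $\overline S$. \qed

\end{document}
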